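# The Model Counting Thresholds of Random CNF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that exactly counting the solutions of a uniformly random sparse CNF formula is #P-hard on average. For random 2-CNF with $n$ variables and $\delta n$ clauses, counting is easy with high probability if $\delta<1/2$ or $\delta>1$. For every $1/2<\delta<1$, an algorithm that is right on nine formulas out of ten can be used to solve all of #P in the worst case. The two thresholds that de Colnet, Laarman and Lee found for OBDDs are therefore thresholds for all algorithms, unless $\mathsf{P}^{\#\mathsf P}=\mathsf{BPP}$. For every $k\ge3$, we show that counting on random $k$-CNF becomes #P-hard exactly at density $1/(k(k-1))$. From that density up to the satisfiability threshold, we also rule out polynomial-size compilation into any language that supports weighted model counting, unless $\#\mathsf P\subseteq\mathsf{FP/poly}$.

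## 1 Introduction

Model counting asks for the number $Z(F)$ of satisfying assignments of a formula $F$. It is #P-complete already for 2-CNF [21]. A standard approach is *knowledge compilation*: translate $F$ into a language, such as OBDD or d-DNNF, in which counting is easy [10]. On random formulas, experiments show that the cost of compilation first rises and then falls as clauses are added [16]. De Colnet, Laarman and Lee [9] proved such a pattern for random 2-CNF with $\delta n$ clauses. The OBDD-size is polynomial for $\delta<1/2$ and for $\delta>1$, and it is $\exp(n^{\Omega(1)})$ in between. They asked what happens for longer clauses and stronger languages.

A lower bound for a particular language cannot tell whether the difficulty lies in the language or in the formulas. Are random formulas in the middle range hard for *every* counting method?

**Contributions.** We answer this question with a worst-case to average-case reduction. Let $\mathcal F_k(n,m)$ be the uniform distribution on $k$-CNFs with $m$ distinct clauses over $n$ variables. Three densities matter. The first is the giant component threshold $\delta_{\rm g}=1/(k(k-1))$. The second is the satisfiability threshold $\delta_{\rm sat}$. The third, $\delta_{\rm con}$, is the point where the increasing function

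$$\rho(\delta)=\frac{\delta k(k-1)}{2}\Big(1-\tfrac12e^{-k\delta/2}\Big)^{k-2}$$

equals $1$. We always have $\delta_{\rm con}\ge2\delta_{\rm g}$. For $k=2$ we have $\delta_{\rm g}=1/2$ and $\delta_{\rm con}=\delta_{\rm sat}=1$. For $k=3$ we have $\delta_{\rm g}=1/6$ and $\delta_{\rm con}\approx0.448$.

A *counter at density $\delta$* is a possibly randomized procedure that, for all large $n$, returns $Z(F)$ with probability at least $9/10$ on input $F\sim\mathcal F_k(n,\delta n)$.

**Theorem 1 (Counting thresholds).** *Fix $k\ge2$ and $\delta>0$, and let $F\sim\mathcal F_k(n,\delta n)$.*

*(I) If $\delta<\delta_{\rm g}$, a polynomial-time algorithm computes $Z(F)$ with high probability.*

*(II) If $\delta_{\rm g}<\delta<\delta_{\rm con}$, every function in #P is computable in bounded-error randomized polynomial time with oracle access to any counter at density $\delta$.*

*(III) If $\delta>\delta_{\rm sat}$, then $Z(F)=0$ with high probability.*

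The new statement is (II). For $k=2$ the theorem classifies every density other than the two thresholds. For $k\ge3$ it locates the onset of hardness exactly, but leaves the densities from $\delta_{\rm con}$ to $\delta_{\rm sat}$ open.

Our second theorem concerns the size of compiled forms and covers those densities too. A *counting language* is given by a polynomial-time query algorithm. A string represents $F$ if, from that string and any nonnegative rational literal weights, the algorithm returns the weighted model count of $F$. OBDD, SDD and d-DNNF are examples.

**Theorem 2 (Compilability in any language).** *Fix $k\ge2$ and $\delta_{\rm g}<\delta<\delta_{\rm sat}$. Suppose that, in some counting language, $F\sim\mathcal F_k(n,\delta n)$ has a representation of polynomial size with probability bounded away from $0$ for all large $n$. Then $\#\mathsf P\subseteq\mathsf{FP/poly}$.*

Two auxiliary lemmas, marked $(\star)$, are proved in the appendix.

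**Related work.** Reductions by polynomial interpolation show average-case hardness for the permanent [19, 14] and for the Sherrington–Kirkpatrick partition function [13]. Those problems have random numerical entries, which a reduction can move along a curve. Boix-Adserà, Brennan and Bresler [4] handle an unweighted problem, counting small cliques in Erdős–Rényi hypergraphs, with an overhead exponential in the degree of the counting polynomial. We know of no earlier #P-hardness result for uniformly random formulas of constant density. Approximate counting and sampling are different problems, with efficient algorithms in wide ranges of density (see [17]).

We use several existing ideas. Interpolation through gadgets goes back to Valiant [21], and trees that implement weights appear for instance in [3]. Section 5 relies on the private circuits of Ishai, Sahai and Wagner [18], and is analogous to Fujii's fault tolerance under postselection [12]. The function $\rho$, the contraction argument and the pure-literal repairs in Section 8 come from work on Gibbs uniqueness by Achlioptas et al. [2] and Chatterjee et al. [7]. Theorem 2 is a non-compilability result in the tradition of Cadoli et al. [5].

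## 2 Known Results on CNF and Circuits

### 2.1 Random CNF

A formula is a set of clauses, each on $k$ distinct variables. The count $Z(F)$ ranges over all available variables, including unused ones. Given literal weights, the weight of an assignment is the product of the weights of its true literals. The *weighted count* is the total weight of the solutions.

The *degree* of a variable is the number of clauses containing it. Two clauses are *neighbors* if they share a variable, and connectivity of clause sets refers to this relation. We round $\delta n$ down and write $[T]=\{1,\dots,T\}$. Distances between distributions are in total variation.

**Theorem 3 (Satisfiability threshold; [8, 15] for $k=2$, [6] for $k\ge3$).** *There is a constant $\delta_{\rm sat}=\delta_{\rm sat}(k)$ such that $F\sim\mathcal F_k(n,\delta n)$ is satisfiable with high probability if $\delta<\delta_{\rm sat}$, and unsatisfiable with high probability if $\delta>\delta_{\rm sat}$.*

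We also use that $\delta_{\rm con}\le\delta_{\rm sat}$ [7], and that for $\delta<\delta_{\rm g}$ all components of $F$ have $O(\log n)$ variables with high probability [20].

### 2.2 Circuits and Polynomials

For a Boolean circuit $C$, let $\operatorname{gap}(C)=\sum_x(-1)^{C(x)}$. Finding the sign of a nonzero gap is #P-hard under Turing reductions. Indeed, suppose a circuit on $N$ bits accepts $a$ inputs. For $j\in[2^N]$, we can build a circuit on $N+2$ bits that accepts $2a+2^{N+1}-2j+1$ inputs. Its gap is $4(j-a)-2$, so binary search finds $a$.

The Berlekamp–Welch algorithm (see [14]) recovers a polynomial of degree at most $D$ from $100D$ values, of which fewer than $49\%$ are wrong. It consists of linear algebra and a polynomial division, so it runs in polynomial time over $\mathbb Q$.

**Theorem 4 (Private circuits [18]).** *Given $C$ and $t$, one can construct in time $\operatorname{poly}(|C|,t)$ a circuit $C'$ with the following property. It takes $2t+1$ shares of each input bit, together with uniform random bits. If the shares are uniform subject to their XORs being $x$, then the XOR of the outputs is always $C(x)$, and the joint distribution of any $t$ wires does not depend on $x$.*

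## 3 Counting Thresholds

*Proof of Theorem 1 (I) and (III).* Below $\delta_{\rm g}$, count the solutions of each component by enumeration and multiply. Above $\delta_{\rm sat}$, apply Theorem 3. ∎

The same observations give polynomial-size OBDDs in both ranges, so the interval in Theorem 2 cannot be widened beyond its endpoints. By Section 2.2 and majority voting, Theorem 1 (II) follows from the next lemma.

**Lemma 5.** *Let $\delta_{\rm g}<\delta<\delta_{\rm con}$. Given a counter at density $\delta$ and a circuit $C$ with $\operatorname{gap}(C)\ne0$, a randomized polynomial-time algorithm finds the sign of $\operatorname{gap}(C)$ with probability at least $0.55$.*

Here is the idea. Above $\delta_{\rm g}$, a small graph can be planted undetectably in a random formula, provided its edges are drawn out into long paths (Section 4). We use these paths as wires. They cannot be isolated, because that would be detectable. Random clauses touch them almost everywhere, and the signal along them decays.

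We can, however, afford a specially designed piece once every logarithmically many steps. There we place a *repeater*, which uses negative weights to invert the preceding stretch of wire. Correlation decay lets us predict that stretch with inverse-polynomial error (Section 8). We encode $C$ so that such errors cannot change the sign of the result (Section 5).

The repeater weights depend on the surrounding formula, and they have too many digits to be planted. We therefore spread them over many unweighted queries, each of which looks uniformly random (Section 6). Section 7 assembles the reduction.

## 4 Random CNF with a Planted Pattern

**Definition 6 (Pattern).** A *pattern* is a $k$-CNF $H$ whose clauses have distinct variable sets and are each declared *loose* or *rigid*. Every loose clause has two variables of degree $2$, and its other variables have degree $1$. Variables in loose clauses are *exposed*. The other variables of $H$ are *protected*.

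The pattern is *$(\Delta,\varepsilon)$-sparse* if it has at most $n^{1/10}$ variables, all of degree at most $\Delta$, and every connected set of $b$ clauses has

- at most $\varepsilon(b+\ln n)$ rigid clauses, and
- at least $(k-1)b+1-\varepsilon b/\ln n$ variables.

To *plant* $H$, regard its variables as some of the $n$ variables and give its loose clauses independent uniform signs. Independently draw a uniform formula $G$ with $\delta n-|H|$ clauses on all the variables that are not protected. Output $G\wedge H$ after a uniform permutation of the variables.

**Lemma 7.** *For every $\delta>\delta_{\rm g}$ and $\Delta$ there is $\varepsilon>0$ such that planting a $(\Delta,\varepsilon)$-sparse pattern gives a distribution within $o(1)$ of $\mathcal F_k(n,\delta n)$, uniformly over the pattern.*

*Proof.* Put $m=\delta n$, $M=2^k\binom nk$ and $\gamma=\delta k(k-1)>1$. Let $H$ have $v$ variables. A *placement* $\varphi$ consists of an injection of these into the $n$ variables and a choice of loose signs. For $F\sim\mathcal F_k(n,m)$, let $A_\varphi$ be the event that $F$ contains $\varphi(H)$ and that no other clause meets a protected variable of $\varphi(H)$. Its probability does not depend on $\varphi$.

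When we plant, $G$ repeats a clause of $H$ with probability $o(1)$. Apart from this event, planting chooses a uniform $\varphi$ and conditions $F$ on $A_\varphi$. The resulting density with respect to $\mathcal F_k(n,m)$ is
$$L(F)=\mathbb E_\varphi\,\mathbf 1[A_\varphi]/\Pr[A_\varphi].$$
Since $\mathbb EL=1$, it suffices to prove $\mathbb EL^2\le1+o(1)$.

*Reduction to connected overlaps.* For $j,p=O(n^{1/10})$, the probability that $j$ given clauses occur and no other clause meets $p$ given variables is $(1+o(1))(m/M)^je^{-k\delta p}$. So if two placements have $j$ clauses and $u$ protected variables in common, then
$$\frac{\Pr[A_\varphi\cap A_\psi]}{\Pr[A_\varphi]\Pr[A_\psi]}\le(1+o(1))(M/m)^je^{k\delta u}.$$

Let $\theta=\psi^{-1}\varphi$, a partial bijection on the variables of $H$. Call a clause *matched* if $\theta$ maps its variable set onto that of a clause. After averaging over loose signs, each matched clause contributes a factor of at most
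$$1+2^{-k}M/m=(1+O(1/n))\,n^{k-1}/(k!\,\delta),$$
with an extra factor $2^k$ if it is rigid. A given $\theta$ with domain size $a$ occurs with probability at most $(n-v)^{-a}=(1+o(1))n^{-a}$. Therefore
$$\mathbb EL^2\le(1+o(1))\sum_\theta n^{-a}\Big(\frac{n^{k-1}}{k!\,\delta}\Big)^{b}2^{kb'}e^{k\delta u},$$
where $b$ clauses are matched and $b'$ of these are rigid.

Split $\theta$ into *pieces*: its restrictions to the components of the matched clauses, and the remaining single variables. The summand is the product of the corresponding weights of the pieces. So the sum is at most the exponential of the total weight of all possible pieces. We show that this total is $o(1)$.

Single variables contribute at most $v^2e^{k\delta}/n=o(1)$. Every other piece is an isomorphism between two connected sets of $b\ge1$ clauses, with signs ignored. Put $\varrho=\varepsilon(b+\ln n)$, and let $C_1,C_2,\dots$ be constants that depend only on $k,\delta,\Delta$. Protected variables lie only in rigid clauses. By sparsity, the piece has weight at most
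$$n^{-1}e^{\varepsilon b}(k!\,\delta)^{-b}C_1^{\varrho}.\tag{1}$$

*Counting connected sets.* Call a clause of a connected set *regular* if it is loose and both of its degree-2 variables have degree $2$ within the set. Any other loose clause has at most one neighbor in the set. Only rigid clauses can have three or more neighbors, so at most $2+k\Delta\varrho$ clauses have at most one. Thus at most $\varrho'=O(\varrho+1)$ clauses are irregular.

In a breadth-first search, the set is determined by its first clause, the positions of its irregular clauses, and the choice of neighbors for each irregular clause. With $z=\min(1,\gamma^{1/4}-1)$, the number of choices of positions is
$$\sum_{i\le\varrho'}\binom bi\le(1+z)^bz^{-\varrho'}.$$
Hence there are at most $|H|\gamma^{b/4}C_2^{\varrho+1}$ connected sets of size $b$.

*Counting isomorphisms.* Given two such sets, build an isomorphism in breadth-first order. The first clause can be mapped in at most $b\,k!$ ways, and a later irregular clause in at most $\Delta k!$ ways. A later regular clause is entered through a variable of degree $2$, so its image is forced. The image of its other degree-2 variable is forced too, which leaves $(k-2)!$ choices. This gives at most $b\,((k-2)!)^bC_3^{\varrho+1}$ isomorphisms.

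Multiply these counts by (1) and use $(k-2)!/(k!\,\delta)=1/\gamma$. The total weight is at most
$$\frac{|H|^2}{n}\,C_4^{\,1+\varepsilon\ln n}\sum_{b\ge1}b\,\big(\gamma^{-1/2}(eC_4)^\varepsilon\big)^b.$$
As $|H|=O(n^{1/10})$, this is $o(1)$ when $\varepsilon$ is small enough. ∎

## 5 From Circuits to Robust Networks

A *network* $\Gamma$ is an oriented simple graph with degrees between $1$ and $8$ and a real $2\times2$ matrix $A_e$ on each edge. Its value is
$$\operatorname{val}(\Gamma)=\sum_{\sigma\in\{0,1\}^{V(\Gamma)}}\ \prod_{e=(u,v)}A_e(\sigma_u,\sigma_v).$$
An *$\eta$-perturbation* changes each matrix entry by at most $\eta$.

**Lemma 8.** *Given a circuit $C$ with $N\ge1$ inputs and nonzero gap, one can construct in polynomial time a network with $E\ge N$ edges and entries in $\{0,\pm1\}$ such that the value of every $\frac1{1000E}$-perturbation has the sign of $\operatorname{gap}(C)$.*

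*Proof.* Apply Theorem 4 with $t=15N$. Write the gate relations of $C'$ as clauses of width at most three. Then give each occurrence of a variable its own variable, and chain these by equivalences. We obtain a CNF $\Phi$ with $S\ge\max(N,2)$ variables. Each variable lies in at most five clauses and shares a clause with at most four other variables.

Every solution $y$ of $\Phi$ encodes an input $x(y)$, and every input has the same number $R\ge1$ of encodings. For a uniform solution, any $t$ coordinates are jointly independent of $x(y)$. A set $O$ of variables holds the outputs, so that
$$\chi(y):=\prod_{o\in O}(-1)^{y_o}=(-1)^{C(x(y))}.$$

Take $S$ copies $y^1,\dots,y^S$ of the variables and introduce the following *factors*:

- the indicator of each clause of $\Phi$, in each copy;
- the indicator of $y^i_v=y^{i+1}_v$, for each variable $v$ and each $i<S$;
- the sign $(-1)^{y^1_o}$, for each $o\in O$.

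The product of the factors, summed over all assignments, is $V=R\operatorname{gap}(C)$. In particular $|V|\ge R\ge1$.

Each factor is a sum of two products of unary functions with values in $\{0,\pm1\}$. For example, a clause is $1$ minus the product of the indicators that its literals are false. We represent each factor by a new vertex, adjacent to its arguments, whose value selects one of the two products. This gives a network of value $V$ with $E\ge N$ edges, and there are at most $E$ factors.

A $\frac1{1000E}$-perturbation replaces each factor $f$ by $f+\epsilon_f$, where $\epsilon_f$ has the same arguments and $|\epsilon_f|\le\frac1{100E}$. Expand the perturbed value as $\sum_{\mathcal J}V_{\mathcal J}$, where $\mathcal J$ is the set of factors at which we take $\epsilon_f$. Then $V_\emptyset=V$. For $|\mathcal J|=j$ we prove three bounds.

*(a) Always, $|V_{\mathcal J}|\le2^S(50E)^{-j}$.* The equalities outside $\mathcal J$ leave at most $2^{S+j}$ assignments, and each contributes at most $(100E)^{-j}$ in absolute value.

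*(b) If $j<S$, then $|V_{\mathcal J}|\le2^NR\,(50E)^{-j}$.* Fix a copy $i$ none of whose clause factors is in $\mathcal J$. Only assignments in which $y^i$ satisfies $\Phi$ contribute. There are $2^NR$ choices for $y^i$, and each has at most $2^j$ contributing extensions.

*(c) If $j<N$, then $|V_{\mathcal J}|\le|V|(50E)^{-j}$.* Keep the copy $i$ from (b) and put $y=y^i$. Call a variable of $\Phi$ *touched* if one of its copies is an argument of a factor in $\mathcal J$. At most $3j$ variables are touched. All copies of an untouched variable $v$ equal $y_v$. So a factor without touched arguments equals $1$, or equals its term in $\chi(y)$.

Sum the product of the remaining factors over the other copies of the touched variables, and multiply by $(-1)^{y_o}$ for each touched $o\in O$. Call the result $g(y)$. Then
$$V_{\mathcal J}=\sum_{y\models\Phi}\chi(y)g(y),\qquad|g|\le(50E)^{-j}.$$
The function $g$ depends only on the touched variables and those sharing a clause with them. These are at most $15j\le t$ coordinates. For a uniform solution, $g(y)$ is therefore independent of $\chi(y)$, and $V_{\mathcal J}=V\cdot\mathbb Eg$. This proves (c).

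There are at most $E^j$ sets of size $j$. The perturbed value thus differs from $V$ by at most
$$|V|\sum_{j\ge1}50^{-j}+2^NR\sum_{j\ge N}50^{-j}+2^S\sum_{j\ge S}50^{-j}\le\tfrac5{49}|V|.\qquad∎$$

## 6 From Weights to Clauses

### 6.1 Gadgets

A *marked formula* is a $k$-CNF with marks on some variables, possibly several on one variable. Let $Z(F;s)$ be its count when every mark on a true variable contributes a factor $s$. This is a polynomial in $s$ whose degree is at most the number of marks.

A *gadget* is a marked formula with a root variable whose variable–clause incidence graph is a tree. Let $Z_0$ and $Z_1$ be its counts at $s=-1$ with the root false and true. It *realizes* $r$ if $Z_0\ne0$ and $Z_1/Z_0=r$. Attaching it by its root to a variable $x$ gives the literal $x$ weight $r$, up to a nonzero global factor that is computable in polynomial time. Negating the root in the gadget's clauses gives the weight to $\neg x$ instead. Two gadgets have the same *shape* if they differ only in the signs of literals.

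**Lemma 9 $(\star)$.** *For every $L\ge1$ there are*

*(a) $2^L$ unmarked gadgets of one shape that realize distinct positive rationals;*

*(b) gadgets of one shape that realize $1,2,\dots,2^L-1$;*

*(c) a gadget with one clause that realizes $0$.*

*Each is constructible in time $\operatorname{poly}(L)$ and has $O(L)$ clauses, $O(1)$ marks and degree $O(1)$. The constants depend only on $k$.*

### 6.2 Hiding a Weight

The next lemma encodes a weight with about $d$ digits in base $B$ by integers of size at most $B^5$. It is essential that the exponent $5$ does not depend on $d$. Gadget size determines the distance between repeaters, and that distance determines the precision we need.

**Lemma 10.** *Let $d\ge4$ and $T\ge1$ be integers, and let $B\ge(d+1)T^d$ be a power of two. Given a rational $\tau\in[-1,1]$, one can efficiently sample an integer polynomial $w$ of degree at most $d$ such that*

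*(i) $|w(1/B)-\tau|\le B^{3-d}$;*

*(ii) for each $t\in[T]$, we have $w(t)\in[B^5]$, and the law of $w(t)$ is within $3/B$ of a law $\mathcal U_t$ that does not depend on $\tau$.*

*Proof.* Choose $\nu$ uniformly in $\lfloor\tau B^d\rfloor+[B^3]$ and, independently, $u$ uniformly in $B^2+[B^2]$. Write $\nu=\sum_{j=0}^da_jB^{d-j}$ with $|a_0|\le1$ and $0\le a_j<B$ for $j\ge1$. Set
$$a(t)=\sum_{j=0}^da_jt^j,\qquad w(t)=a(t)+(Bt-1)u.$$
Then $w(1/B)=\nu/B^d$, which proves (i).

Fix $t\in[T]$ and put $Q=Bt-1$. We have $B-1\le Q\le B^2$ and $|a(t)|\le B^2$, so $w(t)\in[B^5]$. Write $a(t)=r+Qh$ with $0\le r<Q$. Then $|h|\le2B$.

Since $Bt\equiv1\pmod Q$, we have $B^dr\equiv\nu\pmod Q$, and $B$ is invertible modulo $Q$. So $r$ is within $Q/B^3\le1/B$ of uniform. Given $\nu$, the law of $u+h$ is within $2/B$ of that of $u$. Hence $w(t)=r+Q(u+h)$ is within $3/B$ of $r'+Qu$, where $r'$ is an independent uniform residue. ∎

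## 7 Hardness of Counting

Throughout this section, $\delta_{\rm g}<\delta<\delta_{\rm con}$ and all constants depend only on $k$ and $\delta$.

### 7.1 Blocks and Repeaters

A *link* from $x$ to $y$ is a clause $x\vee y\vee u_1\vee\dots\vee u_{k-2}$ with a gadget realizing $0$ attached to each $u_i$. At $s=-1$ it acts, up to a known sign, as the clause $x\vee y$. Its matrix is $J=\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$.

A *block* is a path of clauses in which consecutive clauses share one variable. It consists of one link, then $\ell$ loose clauses, then three links. The last two links form the *repeater*. If the six literals of its three path variables have weights $w_1,\dots,w_6$, the repeater has matrix
$$\operatorname{Rep}(w)=\operatorname{diag}(w_1,w_2)\,J\,\operatorname{diag}(w_3,w_4)\,J\,\operatorname{diag}(w_5,w_6).$$
For a $2\times2$ matrix $X$, put
$$\tau(X)=(X_{00},\,X_{10},\,\det X,\,X_{01}X_{10},\,X_{00},\,X_{01}),\qquad\kappa(X)=X_{00}X_{01}X_{10}.$$
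Direct multiplication gives
$$\operatorname{Rep}(\tau(X))=\kappa(X)\,X.\tag{2}$$

Let $Y$ be the set of exposed variables of a block. Suppose they are independent, with $x$ true with probability $p_x$. Let $W(p)_{ab}$ be the probability that the first $\ell+2$ clauses hold when their two end variables have values $a$ and $b$. Here links are read as 2-clauses.

The matrix $W(p)$ is a product of two copies of $J$, a matrix $\operatorname{diag}(1-p_x,p_x)$ for each exposed path variable, and one matrix for each loose clause. That last matrix has three entries $1$ and one entry $1-\pi$, where $\pi$ is the probability that the clause's $k-2$ other literals are false. Its determinant is $\pm\pi$. Therefore
$$|\det W(p)|\ge\prod_{x\in Y}\min(p_x,1-p_x)^2.\tag{3}$$

The next lemma, proved in Section 8, describes how the surrounding formula acts on the exposed variables.

**Lemma 11.** *For every $a>0$ there are integers $c\ge2$ and $c'$ with the following property. Let $B\to\infty$, $\Lambda=B^c$ and $n\ge B^{c'}$, and let $G\sim\mathcal F_k(n-O(B),\delta n-O(B))$. Fix disjoint variable sets $Y_1,Y_2,\dots$, each of size at most $a\ln B$, with total size at most $B$. With high probability, a polynomial-time algorithm computes from $G$ rationals $p_x\in(0,1)$ such that*

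*(i) $\prod_{x\in Y_i}\min(p_x,1-p_x)^2\ge1/\Lambda$ for every $i$;*

*(ii) $G$ is satisfiable, and the law of a uniform solution on $\bigcup_iY_i$ is a mixture of product distributions, each with marginals $p'$ satisfying $\|p'-p\|_\infty\le\Lambda^{-4}$.*

### 7.2 Proof of Lemma 5

Let $\Gamma$ be the network of Lemma 8, with $E$ edges. We may assume that $E$ is large, since otherwise we enumerate the inputs of $C$.

**The pattern.** Replace each vertex of $\Gamma$ by a variable and each edge by a *wire* of $q$ consecutive blocks. The repeaters have $K=6qE$ weights in total. Put $L=5\log_2B+1$. The parameters $q$, $\ell$, $B$ and $T$ are fixed below.

For $w\in[B^5]^K$, let $H_w$ be the marked formula in which gadgets from Lemma 9(b) supply the weights $w$. Let $s_1,\dots,s_T$ be distinct values from Lemma 9(a). Let $H_{w,j}$ be the unmarked formula obtained by replacing each mark by a gadget realizing $s_j$. All clauses of links and gadgets are rigid. The patterns $H_{w,j}$ differ only in signs, so one formula $G$ can be used to plant them all.

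**The parameters.** We choose them in the following order.

1. The degrees in $H_{w,j}$ are at most some $\Delta$, and each connected set of rigid clauses has size at most $a_0\ln B$. Both $\Delta$ and $a_0$ depend only on $k$. Take $\varepsilon$ from Lemma 7.
2. Put $\ell=\lceil a_0\ln B/\varepsilon\rceil$. Each block then has at most $a\ln B$ exposed variables, for a constant $a$. Take $c$ and $c'$ from Lemma 11, and put $\Lambda=B^c$ and $d=12c+3$.
3. Fix an integer $c''\ge\max(c',10,a_0/\varepsilon)$. Put $n=B^{c''}$ and $q=\lceil c''/a_0\rceil$.
4. Let $D=O(E)$ bound both $dK$ and the number of marks. Put $T=100D$, and let $B$ be the least power of two with $B\ge(d+1)T^d$.

The numbers $c,d,c'',q$ are constants. So $n$ is polynomial in $E$, and the pattern has $O(E\log B)\le B\le n^{1/10}$ variables and clauses.

We check sparsity. A connected set of $b$ clauses that meets $i$ components of rigid clauses contains at least $i-1$ complete stretches of $\ell$ loose clauses. It therefore has at most
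$$(1+b/\ell)\,a_0\ln B\le\varepsilon(b+\ln n)$$
rigid clauses. Its number of variables is $(k-1)b+1$ minus the cycle rank of its incidence graph. That rank is at most the number of wires whose whole path lies in the set, hence at most $b/(q\ell)\le\varepsilon b/\ln n$. So every $H_{w,j}$ is $(\Delta,\varepsilon)$-sparse.

Now draw the loose signs and $G$ once, as in Section 4. For $w\in\mathbb R^K$, let $P(w)$ be the weighted count of the conjunction of $G$, the loose clauses and the links read as 2-clauses, with repeater weights $w$. The auxiliary variables of links and gadgets are omitted. The polynomial $P$ has degree at most $K$. Up to known nonzero factors,
$$Z(G\wedge H_{w,j})\propto Z(G\wedge H_w;s_j),\qquad Z(G\wedge H_w;-1)\propto P(w).\tag{4}$$

**The target weights.** Apply Lemma 11 to the sets of exposed variables of the blocks, and suppose its conclusions hold. Assign the matrix $A=A_e$ to the first block of the wire for $e$, and the identity matrix to its other blocks.

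Consider one block. By (3), the entries of $W(p)^{-1}A/(4\Lambda)$ have absolute value at most $1/2$. Replace those of absolute value below $\Lambda^{-3}$ by $\Lambda^{-3}$, and call the result $X$. Then $\tau(X)\in[-1,1]^6$ and $|\kappa(X)|\ge\Lambda^{-9}$.

Let $\tau\in[-1,1]^K$ collect these weights over all blocks. If the computation does not produce such a vector, put $\tau=0$.

*Claim. If the conclusions of Lemma 11 hold and $\|\hat w-\tau\|_\infty\le\Lambda^{-12}$, then $P(\hat w)$ has the sign of $\operatorname{gap}(C)\prod_{\rm blocks}\kappa(X)$.*

To prove the claim, fix one product distribution $p'$ of the mixture. The entries of $W$ are probabilities of events on at most $a\ln B\le\Lambda$ variables. Hence, entrywise, $W(p')=W(p)+O(\Lambda^{-3})$. By (2), we have $\operatorname{Rep}(\hat w)=\kappa(X)(X+O(\Lambda^{-3}))$ in each block. So the block has matrix
$$W(p')\operatorname{Rep}(\hat w)=\frac{\kappa(X)}{4\Lambda}\big(A+O(\Lambda^{-2})\big).$$

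Different blocks are independent under $p'$, so their matrices multiply. As $q$ is constant, the wire for $e$ has matrix $A_e+O(\Lambda^{-2})$ once the scalars are removed. These matrices form a $\frac1{1000E}$-perturbation $\Gamma_{p'}$ of $\Gamma$. Averaging over the mixture gives
$$P(\hat w)=Z(G)\prod_{\rm blocks}\frac{\kappa(X)}{4\Lambda}\cdot\mathbb E_{p'}\operatorname{val}(\Gamma_{p'}).$$
We have $Z(G)>0$, and by Lemma 8 every value in the average has the sign of $\operatorname{gap}(C)$. The claim follows.

**The queries.** Apply Lemma 10 independently to the coordinates of $\tau$, obtaining a vector $w(t)$ of polynomials. The point $\hat w=w(1/B)$ is within $B^{3-d}=\Lambda^{-12}$ of $\tau$. For each $(t,j)\in[T]^2$, permute the variables of $G\wedge H_{w(t),j}$ uniformly and give the formula to the counter. Replace any answer outside $\{0,\dots,2^n\}$ by $0$.

Fix $(t,j)$. Conditionally on $G$ and the loose signs, the law of $w(t)$ is within $3K/B=o(1)$ of $\mathcal U_t^K$. At this cost we may treat $w(t)$ as independent of both. Given $w(t)$, the query is then obtained by planting a fixed sparse pattern. By Lemma 7, its law is within $o(1)$ of $\mathcal F_k(n,\delta n)$.

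Each answer is thus wrong with probability at most $0.1+o(1)$. By Markov's inequality, fewer than $24\%$ of the answers are wrong with probability at least $0.58-o(1)$.

**Decoding.** Suppose fewer than $24\%$ are wrong. Call $t$ *bad* if at least $49\%$ of its $T$ answers are wrong. Since $0.24<0.49^2$, fewer than $49\%$ of the values $t$ are bad.

For each other $t$, (4) and Berlekamp–Welch recover the polynomial $s\mapsto Z(G\wedge H_{w(t)};s)$. Its value at $-1$ gives $P(w(t))$. We run this procedure for every $t$, recording $0$ if it fails. The polynomial $t\mapsto P(w(t))$ has degree at most $dK\le D$, so a second decoding recovers it. Evaluating at $1/B$ gives $P(\hat w)$ exactly, and the claim gives the sign of $\operatorname{gap}(C)$.

All numbers have polynomial bit length. The success probability is at least $0.58-o(1)\ge0.55$. ∎

## 8 Proof of Lemma 11

Put $\lambda=k\delta/2$, so that $\rho=\lambda(k-1)(1-e^{-\lambda}/2)^{k-2}<1$. We first work on a random tree formula. Each variable has independent $\operatorname{Poisson}(\lambda)$ numbers of child clauses containing it positively and negatively. Each clause has $k-1$ new variables, with independent uniform signs. Depth counts generations of variables. A literal $l$ is *pure* if no child clause of its variable contains $\neg l$. This has probability $e^{-\lambda}$.

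**Repair sets.** Define a set of literals $R(l)$ recursively. It contains $l$. For each child clause containing $\neg l$, choose one of that clause's $k-1$ child literals, say $l'$, and add $R(l')$. We choose a pure literal among the last $k-2$ if there is one, and the first literal otherwise.

The visited clauses form a branching process started from a $\operatorname{Poisson}(\lambda)$ number of individuals. Its offspring law is $\operatorname{Poisson}(\lambda)$ with probability $(1-e^{-\lambda})^{k-2}$, and zero otherwise. This law has exponential moments and mean at most $\rho<1$. Hence
$$S_x=\max(|R(x)|,|R(\neg x)|)$$
has an exponentially decaying tail.

Take a solution of the subtree below the variable of $l$, and make all of $R(l)$ true. The result is again a solution, because every clause that loses a true literal contains a literal of $R(l)$. This map is at most $2^{|R(l)|}$-to-one. So, for a uniform solution of the subtree below $x$,
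$$\Pr[x=0]\ge2^{-S_x}\quad\text{and}\quad\Pr[x=1]\ge2^{-S_x}.\tag{5}$$
This holds for the subtree truncated at any depth. It also holds when the last generation is fixed to feasible values, provided that generation lies at least $S_x$ levels below $x$.

For a set $Y$ of at most $a\ln B$ roots of independent trees, the exponential moment bound gives an integer $c\ge2$ such that
$$\Pr\Big[\sum_{x\in Y}S_x>\tfrac c2\ln B\Big]\le B^{-2}.\tag{6}$$
This fixes $\Lambda=B^c$. Choose $r=O(\log B)$ with $\rho^r\le\Lambda^{-4}B^{-2}$. The expected number of variables at depth $r$ is $B^{O(1)}$. We can therefore choose $r'=O(\log B)$ so that, with probability at least $1-B^{-2}$, all of them have $S_x\le r'$.

**Contraction.** Suppose this last event holds. Truncate the tree at depth $r+r'$ and fix any feasible values at that depth. For a literal $l$, let $h(l)$ be the log-odds that $l$ is false in a uniform solution of its subtree. By (5), $|h(l)|\le r'$ at depth $r$. At smaller depths, with $\phi(h)=e^h/(1+e^h)$,
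$$h(l)=\sum_{C\ni\neg l}g_C-\sum_{C\ni l}g_C,\qquad g_C=-\ln\Big(1-\prod_{i=1}^{k-1}\phi(h(l_i))\Big).\tag{7}$$
The sums range over child clauses, and $l_1,\dots,l_{k-1}$ are the child literals of $C$.

On the unconditioned random tree, define intervals $I(l)$ as follows. At depth $r$ put $I(l)=[-r',r']$. At smaller depths, let $I(l)$ be the range of (7) as its arguments vary in their intervals. Then $I(\neg l)=-I(l)$. Let $\omega_j$ be the expected length of an interval at depth $j$.

Writing $\phi_i=\phi(h(l_i))$, we have
$$0\le\frac{\partial g_C}{\partial h(l_i)}=\frac{(1-\phi_i)\prod_j\phi_j}{1-\prod_j\phi_j}\le\prod_j\phi_j.$$
So the range of $g_C$ has length at most
$$\sum_{i=1}^{k-1}\Big(\int_{I(l_i)}\phi\Big)\prod_{j\ne i}\max_{I(l_j)}\phi.$$

The factors in each term are independent. The sign of $l_i$ is uniform and $\phi(h)+\phi(-h)=1$, so the expected integral is half the expected length of $I(l_i)$. If $l_j$ is pure and has depth less than $r$, then $I(l_j)\subseteq(-\infty,0]$. At such depths the expected maximum is therefore at most $1-e^{-\lambda}/2$.

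A variable has $2\lambda$ child clauses on average. We obtain $\omega_{r-1}\le2r'\lambda(k-1)$, and $\omega_j\le\rho\,\omega_{j+1}$ for $j<r-1$. By Markov's inequality, the root interval has length at most $\Lambda^{-4}$ except with probability $O(B^{-2}\log B)$.

For the root $x$, let $p_x$ be the probability that $x$ is true in a uniform solution of the tree truncated at depth $r$. It is rational and computable by dynamic programming. It corresponds to putting $h=0$ at depth $r$, so its log-odds lie in the root interval. Since $\phi$ is 1-Lipschitz, the following holds except with probability $O(B^{-2}\log B)$:

> $(\ast)$ Under every feasible assignment at depth $r+r'$, the marginal of the root is within $\Lambda^{-4}$ of $p_x$.

By a union bound, with high probability $(\ast)$ holds in all of at most $B$ independent trees. Likewise, (5) and (6) give conclusion (i) for all sets $Y_i$ at once.

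**Transfer to $G$.** The expected total size of these trees to depth $r+r'$ is $B^{O(1)}$. Choose $c'$ so that this size and $B$ are at most $n^{1/20}$. With high probability the total size is then at most $n^{1/10}$.

Explore $G$ breadth-first from $\bigcup_iY_i$. While at most $n^{1/10}$ variables have been seen, the number of new clauses at a variable is hypergeometric and within $O(n^{-9/10})$ of $\operatorname{Poisson}(2\lambda)$. The signs are uniform, and a new clause meets another variable already seen with probability $O(n^{-9/10})$. So the neighborhoods of depth $r+r'$ can be coupled to disjoint independent trees with failure probability $o(1)$. The algorithm computes $p_x$ on these neighborhoods.

Finally, $G$ is satisfiable with high probability because $\delta<\delta_{\rm sat}$. Condition a uniform solution on all variables except those at depth less than $r+r'$ in the trees. The remaining constraints lie in disjoint trees, so the roots become independent. By $(\ast)$, their marginals are within $\Lambda^{-4}$ of $p$. This proves (ii). ∎

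## 9 Compilability in Any Language

With weighted queries we can isolate the wires directly, so correlation decay is not needed. We only have to keep the rest of the formula satisfiable. The next lemma follows by exchanging unit clauses for longer ones, an argument of Friedgut [11] also used in [1].

**Lemma 12 $(\star)$.** *Let $\delta<\delta_{\rm sat}$ and $m\le(\delta+o(1))n$. With high probability, the conjunction of $F\sim\mathcal F_k(n,m)$ with at most $n^{1/(4k)}$ independent uniform literals is satisfiable.*

*Proof of Theorem 2.* Fix $f\in\#\mathsf P$ and a large input length. Encode a verifier circuit for $f$ by clauses with bounded occurrences, and use unary factors to fix its output and the instance $a$. Turn the factors into vertices as in Lemma 8. This gives a network of value $f(a)$ with entries in $\{0,\pm1\}$. Its graph, with $E$ edges, depends only on the input length.

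Form a pattern $H$ by replacing each edge with one block, with $\ell=\lceil\ln n/\varepsilon\rceil$ and no gadgets. Here $\varepsilon$ comes from Lemma 7 with $\Delta=8$. Take $n$ polynomial in $E$ and so large that $H$ has at most $n^{1/(10k)}$ variables. Connected sets of rigid clauses have bounded size, so $H$ is sparse by the calculation in Section 7.2.

Plant $H$. With high probability, no clause of $G$ contains two exposed variables, and at most $n^{1/(5k)}$ clauses contain one. Choose a uniform non-exposed literal from each of these clauses, and let $U$ be the conjunction of the chosen literals. Let $G'$ consist of the other clauses of $G$.

Given their sizes, $G'$ and $U$ are independent, $G'$ is uniform on the variables outside $H$, and $U$ is within $o(1)$ of a list of independent uniform literals. By Lemma 12, the number $Z^*$ of solutions of $G'\wedge U$ is positive with high probability.

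By Lemma 7 and the hypothesis, some planted formula has both $Z^*>0$ and a polynomial-size representation. Our advice consists of that representation, the placement of $H$, the literals of $U$, and $Z^*$.

Now let $a$ be given. Give weight $0$ to the negations of the literals of $U$, and weight $1$ to the other literals outside $H$. The weighted count of the formula is then $Z^*$ times that of $H$. We may use negative weights on $H$: adding a common number $t$ to all literal weights makes the count a polynomial in $t$ of degree at most $n$, which we interpolate from large $t$.

Use zero weights to make the $k-2$ off-path literals of each clause of $H$ false, and keep weight $1$ on all other literals outside the repeaters. The first $\ell+2$ clauses of a block now have an integer matrix $W$ with determinant $\pm1$ and entries at most $2^{\ell+2}$. Let $X$ be $W^{-1}A_e$ with its zero entries replaced by $2^{-n}$, and give the repeater the weights $\tau(X)$. By (2), the block has matrix $\kappa(X)(A_e+O(2^{\ell-n}))$.

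Dividing the weighted count by $Z^*\prod\kappa(X)$ gives $f(a)$ with error at most $2^{O(E+\ell)-n}<1/2$. Rounding gives $f(a)$. ∎

## 10 Discussion and Future Work

The main question left open is whether Theorem 1 (II) holds up to $\delta_{\rm sat}$ for $k\ge3$. The bound $\delta<\delta_{\rm con}$ enters only through Lemma 11. Our proof of that lemma controls every feasible boundary condition, which is impossible beyond the Gibbs uniqueness threshold. Control of typical boundary conditions is not obviously enough, because repeaters also amplify rare events.

The reduction uses exact answers and gives no hardness for approximation within a constant factor. Its exponent depends on $\delta$, and it says nothing about the thresholds themselves. We have not optimized the success probability $9/10$, and list decoding may reduce it substantially.

Finally, the planting, hiding and noise-tolerance arguments use little about clauses. They may also apply to counting independent sets or colorings in random graphs of constant average degree.

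## Appendix – Proofs

*Proof of Lemma 9.* A single variable realizes $1$. Identifying the roots of two gadgets multiplies their values. Negating the root in all its clauses inverts a nonzero value and preserves the shape. Marking the root changes the sign of the value.

(c) Take the clause $x\vee u_1\vee\dots\vee u_{k-1}$ with root $x$ and a mark on $u_1$. Then $Z_1=0$ and $Z_0=-1$.

(a) Put $h=2^{k-2}$ and $b=2^k-2$. Given an unmarked gadget with root $y$ and value $r>0$, add a new root $x$ and a clause $x\vee y\vee u_1\vee\dots\vee u_{k-2}$ with fresh $u_i$. The new gadget realizes
$$f(r)=\frac{h(1+r)}{h(1+r)-1}.$$
In the coordinate $z(r)=(r+1)/(r-1)$, we have
$$z(1/r)=-z(r),\qquad z(f(1))=b+1,\qquad z\big(f(r)/f(1)\big)=-(b\,z(r)+1).$$
Apply the map $r\mapsto f(r)/f(1)$ with an inversion either after it or before it. This sends $z$ to $bz+1$ or to $bz-1$, and both choices give the same shape. Starting from $f(1)$, after $L$ steps we reach any of the values
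$$z=(b+1)b^L+\sum_{j<L}\epsilon_jb^j,\qquad\epsilon_j\in\{\pm1\}.\tag{8}$$
These $2^L$ numbers are distinct and exceed $1$. The gadgets are unmarked and have $O(L)$ clauses and bounded degree.

(b) Given a gadget with root $y$ and value $r$, add a new root $x$ and the clause $x\vee\neg y\vee u_1\vee\dots\vee u_{k-2}$, with the gadget from (c) on each $u_i$. This realizes $1+r$. Since $r+r'=r(1+r'/r)$, we can now realize any fixed arithmetic expression whose intermediate values are nonzero. It takes boundedly many copies of the input gadgets, and boundedly many extra clauses and marks. The resulting shape depends only on the shapes of the inputs.

The expression $(r+1)/(r-1)$, applied to a gadget from (a), realizes the number (8) itself. Add $b-1$ such numbers. The coefficient of $b^j$ for $j<L$ can then be any of the values $2d_j-(b-1)$ with $0\le d_j<b$. So one shape realizes $S_w=S_0+2w>0$ for every $0\le w<b^L$. For $w\ge1$, the expression $(S_w-S_0)/(1+1)$ realizes $w$. As $b\ge2$, this covers $1,\dots,2^L-1$. ∎

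*Proof of Lemma 12.* Put $\eta=n^{-1/(2k)}$ and $L=\lceil n^{2/3}\rceil$. Let $\Phi$ be any satisfiable formula, and let $u\le1/2$ be the fraction of the $2n$ literals that are false in all its solutions. Adding a uniform literal makes $\Phi$ unsatisfiable with probability $u$.

If $u\ge\eta$, a uniform $k$-clause makes $\Phi$ unsatisfiable with probability $(1-o(1))u^k\ge n^{-1/2}/2$. Then $L$ independent clauses do so with probability $1-o(1)\ge u$. Hence, for large $n$ and every formula $\Phi$,
$$\Pr[\Phi\wedge\text{one literal is satisfiable}]\ge\Pr[\Phi\wedge L\text{ clauses is satisfiable}]-\eta.$$

Replace the random literals one at a time by $L$ random clauses, conditioning on everything else. The total loss is at most $\eta\,n^{1/(4k)}=o(1)$, and $o(n)$ clauses are added. The resulting set of clauses is uniform given its size, which is at most $(\delta+o(1))n$. By Theorem 3 and monotonicity, it is satisfiable with high probability. ∎
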